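# Interacting fermions on a segment without boundary counterterms: surface energy, central charge and low-energy spectrum

Claude

*Autonomous unpublished manuscript*

## Abstract

Conformal field theory predicts the finite-size spectrum of a Luttinger liquid with open ends. For non-integrable lattice fermions, Antinucci constructed the ground state energy after adding a tuned, non-local boundary counterterm. He bounded the boundary correction to the specific energy by $L^{-\theta}$, $\theta<1$. We remove the counterterm and compute the correction. For weak finite-range interactions and any filling, the ground state energy has a convergent expansion in the coupling, uniformly in $L$. It consists of a bulk term, a surface term and a universal $1/L$ term with central charge $1$, up to $O(L^{-1-\theta})$. We also prove that the partition function at temperatures of order $1/L$, and the whole low-energy spectrum, converge to those of the compactified free boson.

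# 1. Introduction

## 1.1 Motivations

**Finite-size corrections and conformal invariance.** The ground state energy of a critical open chain of length $L$ is expected to contain a term $-\pi vc/(24L)$, where $v$ is the velocity of the excitations and $c$ is the central charge [Af, BCN]. For a Luttinger liquid [H], bosonization predicts $c=1$ and gives all the levels of order $1/L$ [EA, FG]. In the XXZ chain such levels can be computed by the Bethe ansatz; see [ABBBQ, dVW], and [K] for a rigorous analysis on the ring.

**Constructive Renormalization Group.** Translation invariant, non-integrable fermion chains have been constructed by Renormalization Group (RG) methods [BGPS, BM, BFM]. For non-integrable Ising models, the central charge was computed on the torus in [GM], and boundaries were treated in [AGG, CGG]. In those models the quartic interaction is irrelevant. Boundary effects in models where it is marginal are listed as an open problem in [G].

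**Motivations of this paper.** The closest earlier result is the main theorem of Antinucci [A]. He adds to the open chain a counterterm $\varpi\sum_{x,y}\pi(x,y)\Psi_x^+\Psi_y^-$, whose kernel is fixed by the RG and is bounded by the distance from the boundary to the power $-\theta$. For this modified model he obtains a convergent expansion of the specific ground state energy $f_\Lambda$, with boundary correction at most $C_\theta|\lambda|L^{-\theta}$. He leaves the model without counterterm open.

For real coupling, a bare bound $|f_\Lambda-f_\infty|\le C/L$ follows by cutting bonds. The difficult questions are the convergence of the expansion and the form of the correction. We settle both.

## 1.2 The model and the main result

Let $\Lambda=\{1,\dots,L\}$ and $\ell=L+1$. Let $\Psi_x^\pm$ be the fermionic creation and annihilation operators, $n_x=\Psi_x^+\Psi_x^-$ and $\mathcal N=\sum_x n_x$. We consider $H=T_0+\lambda W$, where
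$$
T_0=\mathcal N-\frac12\sum_{x=1}^{L-1}(\Psi_x^+\Psi_{x+1}^-+\Psi_{x+1}^+\Psi_x^-),\qquad
W=\sum_{y=0}^{L-R}P_y+P^\partial+\bar P^\partial. \tag{1.1}
$$
Here $P$ and $P^\partial$ are fixed, self-adjoint, normal ordered polynomials in $\Psi_1^\pm,\dots,\Psi_R^\pm$. They have real coefficients and no constant term, and they commute with $\mathcal N$. We assume that $P$ is invariant under $x\mapsto R+1-x$. We write $P_y$ for its translate by $y$, and $\bar P^\partial$ for the image of $P^\partial$ under $x\mapsto\ell-x$.

This class contains $\sum_{x,y}\mathsf w(x-y)n_xn_y$ for every real, even, finitely supported $\mathsf w$. It also contains the Dirichlet version used in [A], whose kernel is $\mathsf w(x-y)-\mathsf w(x+y)-\mathsf w(2\ell-x-y)$.

Let $E^{(0)}_{L,N}\le E^{(1)}_{L,N}\le\cdots$ be the eigenvalues of $H$ with $N$ particles. Let $(m_k)_{k\ge0}=(0,1,2,2,3,3,3,\dots)$ list each integer as many times as it has partitions.

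**Theorem 1.1.** *Fix $\kappa,\theta\in(0,1)$. There is $\lambda_0>0$ with the following property. For every $p\in[\kappa,\pi-\kappa]$ there are functions $\mu,e_\infty,e_\partial,v,K,\alpha$ of $\lambda$, independent of $L$, analytic and uniformly bounded for $|\lambda|<\lambda_0$, and real for real $\lambda$, with*
$$(\mu,v,K,\alpha)=(1-\cos p,\ \sin p,\ 1,\ 0)+O(\lambda).$$
*Put $s_N=N+\frac12-p\ell/\pi$ and*
$$
\mathsf E_{L,N}=\mu N+\ell e_\infty+e_\partial+\frac{\pi v}{\ell}\Big(\frac{(s_N-\alpha)^2}{2K}-\frac1{24}\Big).
$$
*The following statements hold as $L\to\infty$, uniformly in $p$ and $\lambda$.*

*(a) If $|s_N|\le\frac14$, then $E^{(0)}_{L,N}$ extends analytically to $|\lambda|<\lambda_0$, and there*
$$E^{(0)}_{L,N}=\mathsf E_{L,N}+O(\ell^{-1-\theta}).$$

*(b) If $\kappa\le\beta/\ell\le1/\kappa$ and $\varphi\in[-1,1]$, then*
$$
\operatorname{Tr}e^{i\varphi\mathcal N-\beta(H-\mu\mathcal N)}
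=\frac{e^{-\beta(\ell e_\infty+e_\partial)}}{\eta(q)}\sum_{N\in\mathbb Z}e^{i\varphi N}q^{(s_N-\alpha)^2/2K}\,\big(1+O(\ell^{-\theta})\big),
$$
*where $q=e^{-\pi v\beta/\ell}$ and $\eta(q)=q^{1/24}\prod_{n\ge1}(1-q^n)$.*

*(c) For real $\lambda$, fixed $k$ and bounded $s_N$,*
$$E^{(k)}_{L,N}=\mathsf E_{L,N}+\frac{\pi v}{\ell}m_k+o(\ell^{-1}).$$

**Corollary 1.2.** *Let $\mu_0$ lie in a compact subset of the band $(0,2)$, and let $\lambda$ be real and small. There is $p$ with $\mu=\mu_0$. The ground state energy $Lf_\Lambda$ of $H-\mu_0\mathcal N$ satisfies*
$$
Lf_\Lambda=\ell e_\infty+e_\partial+\frac{\pi v}{\ell}\Big(\min_{N\in\mathbb Z}\frac{(s_N-\alpha)^2}{2K}-\frac1{24}\Big)+o(\ell^{-1}).
$$
*In particular $f_\infty=e_\infty$ and $f_\Lambda-f_\infty=(e_\infty+e_\partial)/L+O(L^{-2})$.*

**Remark.** Choosing $p=\pi(N+\frac12)/\ell$, part (a) covers every density bounded away from $0$ and $1$. As in [A], the expansion is at fixed Fermi momentum. By the Schwarz lemma, subtracting the free value from any term in (a), including the remainder, gains a factor $|\lambda|$. By (c), the same $v$ determines the gap and multiplies $-1/24$, so the central charge is exactly $1$.

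## 1.3 The outline of the proof

**One boundary coupling.** We unfold the Dirichlet field into a single chiral field, as in [EA, FG]. Following [A, AGG], we split the effective potential into a bulk part and a boundary part, which gains one scaling dimension. We treat the RG step as an analytic map on a Banach space, as in [GMR]. After the kernels are smoothed on the scale of the remaining field, the running coupling *function* of [A] reduces to one running *constant*.

**The beta function.** Three marginal couplings remain: the quartic one, the velocity and the boundary one. We show that their beta function vanishes by comparison with a solvable model. This strategy comes from [BGPS], where the solvable model is the Luttinger model. Ours is the XXZ chain with boundary fields, which also detects the boundary coupling.

**Universality.** The finite-size part of the free energy depends only on the limiting couplings. We identify it in the XXZ chain, without assuming that the Bethe states are complete.

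Sections 2 and 3 construct the RG map, Section 4 controls its flow, and Section 5 proves the theorem. Appendix A contains the Bethe ansatz computation.

# 2. Grassmann integration

## 2.1 The determinant expansion

Let $X$ be a measure space with a pseudometric $d$. A *potential* is a formal sum
$$
V=\sum_{n\ge1}\int V_n(d\xi_1\cdots d\xi_{2n})\,\psi^+_{\xi_1}\cdots\psi^+_{\xi_n}\psi^-_{\xi_{n+1}}\cdots\psi^-_{\xi_{2n}}.
$$
Its kernels are complex measures, antisymmetric in each group of variables. On finite configurations of points we use the weights
$$1,\qquad w=(1+\operatorname{diam})^4,\qquad w_S=(1+\operatorname{diam}+\operatorname{dist}(\cdot,S))^4 .$$
Let $\|V_n\|_w$ be the least constant that bounds the density of every one-point marginal of $w|V_n|$. Put $\|V\|_{r,w}=\sum_nr^{2n}\|V_n\|_w$, and similarly for the other weights.

A covariance is a bounded Borel function $\Gamma(\xi,\xi')=\langle\psi_\xi^-\psi_{\xi'}^+\rangle$. We write $|\Gamma|_w=\|\Gamma\|_w+\sup w|\Gamma|$. We say that $\Gamma$ has *determinant bound* $\mathsf d$ if
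$$\big|\det\big(\langle u_i,u'_j\rangle\Gamma(\xi_i,\xi'_j)\big)_{i,j\le n}\big|\le\mathsf d^{2n}$$
for all $n$, all points and all vectors of norm at most $1$.

A Gram kernel $\langle f_\xi,f'_{\xi'}\rangle$ with $\|f_\xi\|,\|f'_{\xi'}\|\le\mathsf d$ has determinant bound $\mathsf d$. By [PS, Theorem 1.3], this remains true after multiplication by a time ordering $\mathbf 1(x_0>x_0')$ or $\mathbf 1(x_0\le x_0')$. Determinant bounds add under sums, by Laplace expansion.

Let $\mathcal E_\Gamma(V)=\sum_{m\ge1}\frac{(-1)^{m+1}}{m!}\mathcal E^T_\Gamma(V;m)$ be the series of truncated expectations, with its field-independent (vacuum) term removed. Let $V\circ F$ denote the substitution $\psi^\pm_\xi\mapsto\int F^\pm(\xi,\xi')\psi_{\xi'}^\pm d\xi'$. The new variables may belong to a second measure space lying in the same pseudometric space.

**Lemma 2.1.** *Fix $\mathsf d$, $r\ge16\mathsf d$ and $G$. Consider data $(\Gamma,V,F)$ with determinant bound $\mathsf d$, $|\Gamma|_w\le G$, $\|F^\pm\|_w\le\frac18$, and $\|V\|_{r,w}$ sufficiently small. Put $V'=\mathcal E_\Gamma(V)\circ F$.*

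*(i) $V'$ is analytic in the data, and $V\mapsto V'$ is $2$-Lipschitz in $\|\cdot\|_{r,w}$. The vacuum term has a density $\mathfrak e(\xi)=O(\|V\|_{r,w})$, which is also analytic.*

*(ii) For two such data,*
$$
\|V'-\bar V'\|_{r,w_S}+\sup w_S|\mathfrak e-\bar{\mathfrak e}|
\le C\big(\|V-\bar V\|_{r,w_S}+|\Gamma-\bar\Gamma|_{w_S}+\|F-\bar F\|_{w_S}\big).
$$
*Statements (i) and (ii) also hold with every weight replaced by $1$.*

*(iii) Suppose that two data, restricted to isomorphic balls of radius $\varrho$, differ by $O(\varrho^{-4})$ in the unweighted norms. Then the parts of their outputs $(V',\mathfrak e)$ having a point in the concentric ball of radius $\varrho/2$ differ by $O(\varrho^{-4})$.*

*Proof.* We use the Battle–Brydges–Federbush formula (see [GeM]). It writes a truncated expectation of $m$ monomials as a signed sum over spanning trees. Each tree contributes its $m-1$ covariances, times a probability average of determinants $\det(\langle u_i,u_j\rangle\Gamma)$ of the other contracted fields, with unit vectors $u_i$.

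For $m\ge2$ there are $(m-2)!/\prod(d_i-1)!$ trees with degrees $d_i$. There are at most $d_i!\binom{2n_i}{d_i}$ ways to attach the lines to vertex $i$. Each other leg is external, and counts $r/2$, or enters the determinant, and counts at most $2\mathsf d$. The extra factor $2$ allows interpolation between two covariances. The weight $w$ of the whole configuration is at most the product of the weights of its vertices and lines.

Integrate from the leaves towards the leg whose marginal is being estimated. Insert $(r/8)^{\sum d_i-2(m-1)}=1$ and use $d_i\le2^{d_i}$. The $m$-linear term then has $\|\cdot\|_{r/2,w}$ at most
$$(64G/r^2)^{m-1}\prod_{i=1}^m\|V^{(i)}\|_{r,w}. \tag{2.1}$$
The same bound holds for $m=1$. If one factor is measured with $w_S$, it holds for $w_S$, up to a factor $16$. Moreover $\|V\circ F\|_{r,w}\le\|V\|_{r/8,w}$. By multilinearity, these bounds prove the claims about $V'$ at fixed $\Gamma$.

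Along a linear interpolation $\Gamma_\tau$, Wick's rule writes $\partial_\tau\mathcal E_{\Gamma_\tau}(V)$ as two terms. In the first, $\dot\Gamma$ joins two legs of $\mathcal E_{\Gamma_\tau}(V)$; in the second, it joins two copies of it. Both have $\|\cdot\|_{r/4,w_S}\le C|\dot\Gamma|_{w_S}$. This proves (ii) for $V'$.

For $\Gamma_\tau=\tau\Gamma$, the same identity shows that the vacuum term has density
$$
\mathfrak e(\xi)\,d\xi=-\int_0^1d\tau\int_{\xi'}\mathcal E_{\tau\Gamma}(V)_1(d\xi\,d\xi')\,\Gamma(\xi',\xi).
$$
Thus $\mathfrak e$ inherits the bounds on the quadratic kernel.

For (iii), compare each set of data with its restriction to the ball, using (ii) with $S$ the complement of the ball. Then compare the two restrictions by the unweighted version of (ii). ∎

## 2.2 Free propagators and reflections

We use points $\xi=(x_0,x,\omega)$ with $\omega=\pm$; distances ignore $\omega$. There are three geometries:

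- the plane;
- the half-plane $x\ge0$;
- the cylinder $g=(\ell,\beta,s,\varphi)$, where $0\le x\le\ell$ and $\psi^\mp(x_0+\beta)=-e^{\mp i\varphi}\psi^\mp(x_0)$.

For a cylinder, $\ell$ is any positive real number and $t=\beta/\ell$. Dilations of $g$ act on $\ell$ and $\beta$.

A symbol $A\in C^7_c(\mathbb R^2)$ defines on the half-plane the *multiplier*
$$
A(\xi,\xi')=\int\frac{d\mathbf k}{(2\pi)^2}A(\mathbf k)\,e^{-ik_0(x_0-x_0')-ik(\omega x-\omega'x')},\qquad \mathbf k=(k_0,k).
$$
On the plane we insert $\delta_{\omega\omega'}$. On the cylinder we replace the integral by $(2\ell\beta)^{-1}$ times the sum over
$$\mathcal D_g=\frac{2\pi\mathbb Z+\pi+\varphi}{\beta}\times\frac\pi\ell\Big(\mathbb Z+\frac12+s\Big).$$
In each geometry, composition of multipliers corresponds to the product of symbols.

The Fourier transform of $A$ is $O((1+|\mathbf x|)^{-7})$. From now on $S=\{x\le0\}$. The half-plane kernel, extended by zero, differs from the plane kernel by a term of finite $|\cdot|_{w_S}$. By Poisson summation, the cylinder kernel is a sum of images of the half-plane kernel, multiplied by phases. It is invariant under the mirror
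$$\mathsf M:\ \psi_\omega^\mp(x_0,x)\mapsto e^{\pm i\pi\omega(1/2-s)}\psi_{-\omega}^\mp(x_0,\ell-x).$$

Fix $0<c<\frac12\kappa\sin\kappa$. Call $g$ *admissible* if $|\varphi|\le1$, $t\ge c$, and $|\mathbf k|\ge c/\ell$ on $\mathcal D_g$. This property is invariant under dilations. For $|\varphi|\le1$ it holds in the two cases that we need:
$$c<t<2/c,\qquad\text{or}\qquad t>c\ \text{ and }\ |s|\le\tfrac14. \tag{2.2}$$

If $g$ is admissible and $\ell\ge c$, comparison with the integral over the cells of the grid gives
$$\frac1{2\ell\beta}\sum_{\mathbf k\in\mathcal D_g,\ |\mathbf k|\le1}\frac1{|\mathbf k|}\le C. \tag{2.3}$$
Hence symbols bounded by a constant times $|\mathbf k|^{-1}\mathbf 1(|\mathbf k|\le1)$ have a uniform Gram bound in all these geometries.

# 3. Renormalization Group

## 3.1 Single scale integration and dressed theory

Let $0\le\chi\le1$ be smooth and radial, equal to $1$ for $|\mathbf k|\le\frac12$ and to $0$ for $|\mathbf k|\ge1$. Put $\tilde\chi=\chi(\cdot/2)$, and let $\gamma$ be a large integer. For small $z\in\mathbb C$ and small complex $\sigma\in C^7[-2,2]$ with $\sigma(0)=0$, define
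$$
D_\sigma=-ik_0+k(1+\sigma(k)),\qquad
\Gamma=\frac1{D_\sigma}\Big(\frac{\chi}{1+z\chi}-\frac{\chi(\gamma\,\cdot)}{1+z}\Big).
$$
The symbol $\Gamma$ vanishes near the origin. Let $Q_\sigma$ be the quadratic potential with symbol $\tilde\chi^2D_\sigma$. Let $\mathcal S$ be the substitution $\psi(\xi)\mapsto\gamma^{-1/2}(\tilde\chi\psi)(\xi/\gamma)$, which rescales and smooths the kernels. One RG step is
$$\mathcal TV(\psi)=\big[\mathcal S\,\mathcal E_\Gamma(V-zQ_\sigma)\big]\big((1+z)^{-1/2}\psi\big).$$

By (2.3), the determinant bound of $\Gamma$ is independent of $\gamma$. We therefore fix $r$ before $\gamma$. Lemma 2.1 applies with distance $d/\gamma$ and $F=(\gamma(1+z))^{-1/2}\tilde\chi(\gamma\,\cdot)$, whose norm is $O(\gamma^{-1/2})$. The final relabelling $\xi\mapsto\xi/\gamma$ multiplies norms by $\gamma^2$. Thus $\mathcal T$ is $2\gamma^2$-Lipschitz on small potentials.

On a cylinder, the Gaussian integration $P_\sigma$ with covariance $\chi/D_\sigma$ involves finitely many modes. Move $zQ_\sigma$ into it, split off the covariance $\Gamma$, and use $\tilde\chi\chi=\chi$. This gives the exact identity
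$$
\int_gP_\sigma(d\psi)e^{-V}=e^{-\mathcal F(V)}\int_{g/\gamma}P_{\sigma(\cdot/\gamma)}(d\psi)e^{-\mathcal TV},\qquad
\mathcal F(V)=\int\mathfrak e-\sum_{\mathcal D_g}\log(1+z\chi). \tag{3.1}
$$

**The space of states.** Let $\mathbb B$ be the Banach space of triples $\mathbf V=(\sigma,V,V^\partial)$ with finite norm $\|\sigma\|_{C^7}+\|V\|_{r,w}+\|V^\partial\|_{r,w_S}$, subject to the following conditions.

- $\sigma(0)=0$.
- $V$ lives on the plane and $V^\partial$ on the half-plane. Both are invariant under time translations, and $V$ is invariant under $(x,\omega)\mapsto(-x,-\omega)$.
- $V_1$ is diagonal in $\omega$ and translation invariant. We call its symbol $\hat V_1$.
- The *forward part* of $V_2$, where $\omega_1\ne\omega_2$ and $\omega_3\ne\omega_4$, is translation invariant.

The associated half-plane potential is $V^+=V|_++V^\partial$, where $|_+$ restricts all points to $x\ge0$. With $z=i\partial_{k_0}\hat V_1(0)$, set
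$$\mathcal R\mathbf V=\big(\sigma(\cdot/\gamma),\ \Pi\mathcal TV,\ \mathcal TV^+-(\mathcal TV)|_+\big).$$

The projection $\Pi$ restores the last two conditions. It deletes the off-diagonal quadratic kernel. If $M$ is the diagonal quadratic kernel or the forward quartic kernel, it replaces $M$ by
$$\frac1{2n}\sum_{i=1}^{2n}M(\xi_1-\mathbf x_i,\dots,\xi_{2n}-\mathbf x_i),$$
where $\mathbf x_i$ is the position of $\xi_i$. This operation is bounded on continuous kernels, and the kernels of $\mathcal TV$ are continuous.

Lemma 2.1(ii), applied to the plane and half-plane data, bounds the third component of $\mathcal R\mathbf V$. So $\mathcal R$ is analytic near $0\in\mathbb B$, and $\mathcal R0=0$. It commutes with the antilinear involution $\mathsf T$ that conjugates $\sigma$ and the kernels and flips every $\omega$.

**Lattice symmetric states.** Given $p$, let $\mathbb B_j$ consist of the states whose bulk part is invariant under
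$$\psi^\mp_\omega(x_0,x)\mapsto e^{\mp i\omega p}\psi^\mp_\omega(x_0,x+\gamma^{-j}).$$
Let $\mathbb B_\infty$ consist of those whose bulk part is invariant under all translations and, separately, all such phase rotations. This space is independent of $p$ and is contained in every $\mathbb B_j$.

After smoothing, each leg has momentum at most $2$. A kernel with $2n$ legs therefore has total momentum in $[-4n,4n]$. The symmetry defining $\mathbb B_j$ confines this momentum to $2\pi\gamma^j\mathbb Z$ for the diagonal quadratic and forward quartic kernels. For the off-diagonal quadratic kernel it confines it to $\gamma^j(\pm2p+2\pi\mathbb Z)$.

For large $j$, depending on $\kappa$, the first two kernels are thus translation invariant and the third vanishes. Consequently $\mathcal R$ maps $\mathbb B_j$ to $\mathbb B_{j+1}$ and $\mathbb B_\infty$ to itself, and **$\Pi$ acts trivially on these states**.

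## 3.2 Relevant, marginal and irrelevant terms

Let $\mathbf n\in\mathbb B_\infty$ be the state whose plane and half-plane potentials are quadratic with symbol $\tilde\chi^2$, and whose $\sigma$ is zero. The definitions give
$$d\mathcal R(\sigma,0,0)\,\mathbf n=\gamma\mathbf n. \tag{3.2}$$

**Proposition 3.1.** *For $\gamma$ large, $\mathcal L=d\mathcal R(0)$ has an invariant splitting $\mathbb B=\mathbb C\mathbf n\oplus\mathbb B^c\oplus\mathbb B^s$. The space $\mathbb B^c\subset\mathbb B_\infty$ has dimension $3$, and $\mathcal L$ is the identity on it. On $\mathbb B^s$, which contains the states $(\sigma,0,0)$, the spectral radius is less than $\gamma^{-\theta}$.*

*Proof.* In this proof, constants are independent of $\gamma$. Contractions lower the degree, and the boundary part does not feed the bulk. Hence $\mathcal L$ is block triangular in
$$\sigma,\quad V_{\ge3},\quad V_2,\quad V_1,\quad V^\partial_{\ge2},\quad V_1^\partial .$$
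The first block has norm $O(1/\gamma)$.

*Power counting.* We claim that
$$
\|\mathcal SV_n\|_w\le C^n\gamma^{2-n}\|V_n\|_w,\qquad
\|\mathcal SV_n^\partial\|_{w_S}\le C^n\gamma^{1-n}\|V_n^\partial\|_{w_S}. \tag{3.3}
$$
The first bound follows from scaling. For the second, let $m=\operatorname{diam}+\operatorname{dist}(\cdot,S)$, which is at least the abscissa of every leg. We have
$$\frac{1+m/\gamma}{1+m}\le\frac1{1+m}+\frac1\gamma .$$
So a weighted marginal of the rescaled kernel is at most $C\gamma^{2-n}\big((1+\gamma x)^{-4}+\gamma^{-4}\big)\|V_n^\partial\|_{w_S}$. Convolution with a rapidly decreasing function turns the bracket into $O(1/\gamma)$, which proves (3.3). By (2.1) and (3.3), the blocks $V_{\ge3}$ and $V^\partial_{\ge2}$ have norm $O(1/\gamma)$.

*Localization.* The kernel of $\mathcal SV_n$ is the integral, against $\gamma^{-n}V_n$, of a product of Schwartz functions centred at the points $\xi_i/\gamma$. Taylor expand this product around a common position. In the bulk use the position of $\xi_1$, and let $m$ be the diameter. For boundary kernels use the projection of $\xi_1$ on the boundary, with $m$ as above.

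For $m\le\gamma$, the remainder of order $k\in\{1,2\}$ is at most $C(m/\gamma)^k$ times a product of rapidly decreasing functions. For $m>\gamma$, bound the product and its Taylor polynomial separately. The product gains $C\gamma^{-4}$ from the ratio of the weights, and the polynomial obeys the same bound $C(m/\gamma)^k$. For the boundary kernel we also use that the mass of $m|V_1^\partial|$ per unit time is at most $C\|V^\partial_1\|_{w_S}\int_0^\infty(1+x)^{-3}dx$. The three remaining blocks are then as follows.

1. *The block $V_1$.* On kernels with $\hat V_1(0)=0$ and $\nabla\hat V_1(0)=0$, the choice $k=2$ gives norm $O(1/\gamma)$. A complement is spanned by the symbol $\tilde\chi^2$, the symbol $O_1=k\tilde\chi^2$, and $Q_0$. These are eigenvectors with eigenvalues $\gamma$, $1$ and $0$.

2. *The block $V_2$.* By anticommutativity, only the forward part has a non-zero local term. Its coefficient $l(V_2)$ is constant by translation invariance. Hence $\mathcal SV_2=l(V_2)O_2+O(\|V_2\|_w/\gamma)$, where
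$$O_2=\int d\mathbf x\prod_\omega(\tilde\chi\psi^+)_\omega(\tilde\chi\psi^-)_\omega .$$
Since $\mathcal SO_2=O_2$ and $l\circ\mathcal S=l$, this block has a simple eigenvalue $1$. On $\ker l$ its norm is $O(1/\gamma)$.

3. *The block $V_1^\partial$.* On the half-plane, $(\tilde\chi\psi)_\omega$ is a smooth function of $\omega x$. Its value at $x=0$ is therefore independent of $\omega$. There is a single local term,
$$O_3=\int dx_0\,(\tilde\chi\psi^+)(\tilde\chi\psi^-)\big|_{x=0},$$
whose coefficient is the integral of $V_1^\partial$ per unit time. As in item 2, the block has a simple eigenvalue $1$ and norm $O(1/\gamma)$ on an invariant complement.

Outside a disc of radius $C/\gamma$, the spectrum thus consists of $\gamma$ and $1$, with algebraic multiplicities $1$ and $3$. The same count holds in $\mathbb B_\infty$, so the corresponding spectral subspaces lie in $\mathbb B_\infty$.

*Absence of Jordan blocks.* At $\sigma=z=0$ the symbol $\Gamma$ is odd. Hence the bulk tadpole of $O_2$ vanishes, and the bulk part of $\mathcal L$ fixes $O_1$ and $O_2$. Oddness also implies that $\mathcal L$ commutes with the exchange $\psi^+\leftrightarrow\psi^-$. Under this exchange $O_1$ and $O_2$ are even, while $O_3$ is odd. So the even part of the generalized eigenspace for $1$ projects isomorphically onto the span of $O_1,O_2$, and the odd part is $\mathbb CO_3$. On both parts $\mathcal L$ is the identity. ∎

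From now on $\gamma$ is fixed, and constants may depend on it.

## 3.3 From the half-line to the segment

Given a state $\mathbf V$ and a cylinder $g$, define a potential $\widehat{\mathbf V}$ on the cylinder as follows. Keep the configurations of $V^+$ with diameter at most $c\ell/4$ and mean abscissa at most $\ell/2$, with weight $\frac12$ when the mean equals $\ell/2$. Project them on the cylinder, and add their image under $\mathsf M$.

We use this construction in two situations. Either $\mathbf V\in\mathbb B_\infty$, or $\mathbf V\in\mathbb B_j$ with $\gamma^j\ell\in\mathbb N$ and $s\equiv\frac12-p\gamma^j\ell/\pi \pmod 1$. In both, the bulk part is invariant under $\mathsf M$.

**Lemma 3.2.** *There are bounded analytic functions $\bar e,\bar b$ of the small state $\mathbf V$ such that, in these two situations, for admissible $g$ with $\ell\ge c$,*
$$
\|\mathcal T\widehat{\mathbf V}-\widehat{\mathcal R\mathbf V}\|_{r,1}\le C\|\mathbf V\|\ell^{-4},\qquad
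|\mathcal F(\widehat{\mathbf V})-\beta(\ell\bar e+\bar b)|\le Ct\ell^{-2}.
$$
*Here $\mathcal T$ and $\mathcal F$ use the parameters $\sigma,z$ of $\mathbf V$.*

*Proof.* Everything is invariant under $\mathsf M$ and time translations. It is therefore enough to work in a bounded number of balls of radius $c\ell/4$ centred in $\{x\le\ell/2\}$. Each is isometric to a ball in the half-plane. There, cylinder and half-plane multipliers differ by $O(\ell^{-4})$, by the image formula.

The same is true of $\widehat{\mathbf V}$ and $V^+$. The configurations discarded because of their diameter have weight at least $(c\ell/4)^4$. On those with mean abscissa at least $\ell/2$, the bulk parts agree, and each boundary part is evaluated at distance at least $\ell/4$ from its boundary. This comparison also applies to $\mathcal R\mathbf V$, whose half-plane potential is $\mathcal TV^+$ because $\Pi$ acts trivially. Lemma 2.1(iii) gives the first bound, and the Schwarz lemma supplies the factor $\|\mathbf V\|$.

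Let $\mathfrak e$ and $\mathfrak e^+$ be the plane and half-plane vacuum densities, summed over $\omega$. By Lemma 2.1, $\mathfrak e^+-\mathfrak e=O((1+x)^{-4})$, and the cylinder density is $\mathfrak e^++O(\ell^{-4})$ for $x\le\ell/2$. The function $\mathfrak e$ is even, and is either constant or periodic with a period dividing $\ell$. So $2\int_0^{\ell/2}\mathfrak e$ is exactly $\ell$ times its mean. Applying Poisson summation to the last term of (3.1), we obtain the second bound with
$$
\bar e=\operatorname{mean}(\mathfrak e)-2\int\frac{d\mathbf k}{(2\pi)^2}\log(1+z\chi),\qquad
\bar b=2\int_0^\infty(\mathfrak e^+-\mathfrak e)\,dx. \qquad∎
$$

## 3.4 Ultraviolet integration

Put $H_0=(T_0-(1-\cos p)\mathcal N)/\sin p$, whose dispersion relation is $\varepsilon(k)=(\cos p-\cos k)/\sin p$. Let $U(a)$ be a polynomial in finitely many complex parameters $a$, with $U(0)=0$, which has the form of $W$ in (1.1) for real $a$. Define
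$$Z=\operatorname{Tr}e^{i\varphi\mathcal N-\beta(H_0+U(a)+\nu\mathcal N)},$$
and let $Z_0$ be its value at $\nu=a=0$.

Choose $N$ with $|s_N|\le1$, and assume that $g=(\ell,\beta,s_N,\varphi)$ is admissible. Write $g_j,\ell_j,\beta_j$ for the quantities dilated by $\gamma^{-j}$. Define $\sigma_j=O(\gamma^{-j})$ by
$$\gamma^j\varepsilon(p+\gamma^{-j}k)=k(1+\sigma_j(k)).$$

**Lemma 3.3.** *Fix $j_0$ large. For small $(\nu,a)$ there are $\mathbf V_{j_0}\in\mathbb B_{j_0}$ and numbers $e_{uv},b_{uv}$, independent of $g$, such that*
$$
\frac Z{Z_0}=e^{-\beta(\ell e_{uv}+b_{uv})+\Phi_{uv}}\int_{g_{j_0}}P_{\sigma_{j_0}}(d\psi)\,e^{-\widehat{\mathbf V}_{j_0}-Y_{j_0}},
$$
*with $\Phi_{uv}=O(t\ell^{-2})$ and $\|Y_{j_0}\|_{r,1}\le C(|\nu|+|a|)\ell^{-4}$. All these quantities are analytic in $(\nu,a)$, with bounds uniform in $p$. Moreover*
$$\mathbf V_{j_0}(0,0)=(\sigma_{j_0},0,0),\qquad\partial_\nu\mathbf V_{j_0}(0,0)=\gamma^{j_0}\mathbf n, \tag{3.4}$$
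*and $\mathbf V_{j_0}(\bar\nu,\bar a)=\mathsf T\mathbf V_{j_0}(\nu,a)$.*

*Proof.* By the Dyson series and Wick's rule, $Z/Z_0$ is the Gaussian expectation of $\exp(-\int_0^\beta(U+\nu\mathcal N)\,dx_0)$ with covariance
$$
\frac2{\ell\beta}\sum_{k_0}\ \sum_{k\in\frac\pi\ell\{1,\dots,L\}}\frac{e^{-ik_0(x_0-x_0')}\sin kx\,\sin kx'}{-ik_0+\varepsilon(k)}.
$$
Equal times are read as $x_0-x_0'=0^-$. The infrared part is obtained by inserting $\chi(\gamma^{j_0}(k_0,k-p))$. It is exactly the covariance, under $P_{\sigma_{j_0}}$, of
$$
\Psi^\mp(\mathbf x)=\gamma^{-j_0/2}\sum_\omega\omega\,e^{\mp i\omega px}(\tilde\chi\psi^\mp)_\omega(\gamma^{-j_0}\mathbf x). \tag{3.5}
$$

The remaining symbol, extended evenly in $k$, is $(1-ik_0)^{-1}$ plus a smooth function that is $O((1+k_0^2)^{-1})$ together with all its derivatives. This smooth part gives a rapidly decreasing Gram kernel. The first part gives
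$$
\frac{\delta_{xx'}}{1+e^{i\varphi-\beta}}\Big(e^{-|x_0-x_0'|}\mathbf 1(x_0>x_0')-e^{i\varphi}e^{-|x_0+\beta-x_0'|}\mathbf 1(x_0\le x_0')\Big).
$$
It has a uniform determinant bound by [PS], because $e^{-|x_0|}$ is positive definite. The same facts hold for the lattice line and half-line at $\beta=\infty$, and the three geometries are again related by images.

Apply Lemma 2.1 to this ultraviolet covariance, with distance $\gamma^{-j_0}d$ and with $F$ given by (3.5). The norm of $F$ is $O(\gamma^{-j_0/2})$. We may enlarge $r$ for this step, since $U$ is a polynomial. The line and the half-line define $\mathbf V_{j_0}$, which lies in $\mathbb B_{j_0}$ by the momentum argument of Section 3.1. The proof of Lemma 3.2, with lattice sums for the vacuum term, gives the error bounds. The identity for $Z/Z_0$ holds order by order, and hence holds by analyticity.

Finally, insert (3.5) in $\int dx_0\sum_x\Psi^+\Psi^-$. On the half-line use oddness to write the sum as half the sum over $\mathbb Z$. Since the fields are band limited, the oscillating terms vanish and the other sums equal integrals. This gives (3.4). The last assertion follows because the lattice kernels are real. ∎

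## 3.5 Short memory property

Let $J$ be the first index with $\ell_J<c$. By admissibility, the covariance on $g_J$ is zero.

Take *any* sequence of small states $\mathbf V_j\in\mathbb B_j$, $j\ge j_0$. Start from the $Y_{j_0}$ of Lemma 3.3. For $j<J$, using the parameters $\sigma,z$ of $\mathbf V_j$, define
$$
Y_{j+1}=\mathcal T(\widehat{\mathbf V}_j+Y_j)-\widehat{\mathcal R\mathbf V_j},\qquad\mathcal F_j=\mathcal F(\widehat{\mathbf V}_j+Y_j).
$$
Put $\mathcal F_j=0$ for $j\ge J$, and
$$\Phi=\Phi_{uv}+\sum_{j\ge j_0}\Big[\beta_j\big(\ell_j\bar e(\mathbf V_j)+\bar b(\mathbf V_j)\big)-\mathcal F_j\Big].$$
If, up to index $J$, the sequence is the $\mathcal R$-orbit of $\mathbf V_{j_0}(\nu,a)$, iteration of (3.1) gives
$$
\log\frac Z{Z_0}=-\beta\ell\Big(e_{uv}+\sum_j\gamma^{-2j}\bar e(\mathbf V_j)\Big)-\beta\Big(b_{uv}+\sum_j\gamma^{-j}\bar b(\mathbf V_j)\Big)+\Phi. \tag{3.6}
$$

**Proposition 3.4.** *The function $\Phi$ is analytic and $O(t)$. For two sequences,*
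$$|\Phi-\Phi'|\le Ct\sum_j\gamma^{-|j-J|}\|\mathbf V_j-\mathbf V_j'\|. \tag{3.7}$$
*Changing $(\nu,a)$ with the sequence fixed changes $\Phi$ by $O(t/\ell)$.*

*For a constant sequence $\mathbf V\in\mathbb B_\infty$, we have $\Phi=\Phi^*(\mathbf V;g)+O(t/\ell)$. The function $\Phi^*$ is analytic in $\mathbf V$, independent of the model and of $p$, and invariant under $g\mapsto\gamma g$. If $\mathcal R\mathbf V=\mathbf V$, then $e^{\Phi^*}$ is continuous in $g$.*

*Proof.* By Lemma 3.2,
$$\|Y_{j+1}\|_{r,1}\le2\gamma^2\|Y_j\|_{r,1}+C\|\mathbf V_j\|\ell_j^{-4}.$$
Since $2\gamma^2<\gamma^4$, the norm of $Y_j$ is at most a small constant times $\ell_j^{-4}$. So the iteration stays in its domain. The $j$-th summand of $\Phi$ is $O(t\ell_j^{-2})$ for $j<J$ and $O(t\ell_j)$ for $j\ge J$.

Now vary only $\mathbf V_i$. By Cauchy's estimate, the bounds just obtained for $Y_{i+1}$ and for the $i$-th summand are also Lipschitz constants, up to a factor $C$. A change of size $\delta\,\ell_i^{-4}$ in $Y_{i+1}$ changes $\mathcal F_j$, for $i<j<J$, by at most
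$$Ct\ell_j^2(2\gamma^2)^{j-i}\delta\,\ell_i^{-4}=Ct\delta\,2^{j-i}\ell_i^{-2}.$$
The sum over $j$ is at most $Ct\delta\gamma^{-(J-i)}$. This proves (3.7). Applied to $Y_{j_0}$, it proves the statement about $(\nu,a)$.

For constant $\mathbf V\in\mathbb B_\infty$, we can omit $\Phi_{uv}$ and start at any index $i$ with $Y_i=0$. By the same estimate, the result converges as $i\to-\infty$, with error $O(t/\ell_i)$. The limit is $\Phi^*$.

If $\mathbf V$ is a fixed point, (3.1) shows that the exponential of this approximation is $\int_{g_i}P_0(d\psi)e^{-\widehat{\mathbf V}}$ times an explicit continuous factor. The kernels of a fixed point are continuous functions, so this finite-dimensional integral is continuous in $g$. Locally uniform convergence completes the proof. ∎

# 4. Flow of the running coupling constants

## 4.1 Fixing the chemical potential

Write $\mathbf V^c$ for the component of $\mathbf V$ in $\mathbb B^c$. The operator $\mathcal L-1$ is invertible on $\mathbb C\mathbf n\oplus\mathbb B^s$. For small $u\in\mathbb B^c$, the implicit function theorem in $\mathbb B_\infty$ therefore gives an analytic family $\mathbf V^*(u)=u+O(|u|^2)$ such that
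$$\mathbf V^*(u)^c=u,\qquad\mathcal R\mathbf V^*(u)=\mathbf V^*(u)+B(u),\qquad B(u)\in\mathbb B^c.$$
We call $B=O(|u|^2)$ the *beta function*. The modified map $\tilde{\mathcal R}\mathbf V=\mathcal R\mathbf V-B(\mathbf V^c)$ fixes every $\mathbf V^*(u)$ and maps $\mathbb B_j$ to $\mathbb B_{j+1}$.

**Lemma 4.1.** *For $j_0$ large there are analytic functions $\nu(a)$ and $u(a)$, vanishing at $0$, such that the $\tilde{\mathcal R}$-orbit $\tilde{\mathbf V}_j(a)$ of $\mathbf V_{j_0}(\nu(a),a)$ stays small and*
$$\|\tilde{\mathbf V}_j(a)-\mathbf V^*(u(a))\|\le C\gamma^{-\theta j}. \tag{4.1}$$
*The domain and the bounds are uniform in $p$. Moreover $\nu(\bar a)=\overline{\nu(a)}$ and $u(\bar a)=\mathsf Tu(a)$.*

*Proof.* Look for an orbit $\mathbf V^*(u)+X_i$, $i\ge0$, with $\sup_i\gamma^{\theta i}\|X_i\|<\infty$. Prescribe the component $\mathbf m$ of its initial point in $\mathbb B^c\oplus\mathbb B^s$. This is an analytic equation for $(u,X)$, whose linearization at $0$ is
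$$X_{i+1}-\mathcal LX_i=f_i,\qquad u+X_0^c=\mathbf m^c,\qquad X_0^s=\mathbf m^s.$$
This system is boundedly invertible. Solve the stable component forwards, solve the other two backwards from infinity, and then determine $u$.

We obtain an orbit of size $O(\|\mathbf m\|)$, whose initial $\mathbf n$-component is an analytic function $h(\mathbf m)$. By uniqueness, $h$ and $u$ vanish at $\mathbf m=(\sigma,0,0)$.

It remains to choose $\nu$ so that $\mathbf V_{j_0}(\nu,a)$ lies on the graph of $h$. By (3.4), this equation holds at $(0,0)$, and its $\nu$-derivative there is exactly $\gamma^{j_0}$. The implicit function theorem applies uniformly in $p$. The symmetry follows from uniqueness. ∎

## 4.2 The reference model

The reference model is the open XXZ chain with boundary fields. We take $p=1$, so that $p<\pi/2$ and $p/\pi$ is irrational. With $a=(\delta,\Delta,h)$, it is defined by
$$
H_0+U(a)=\frac{1+\delta}{\sin p}\Big(T_0-\mathcal N+\Delta\sum_{x=1}^{L-1}n_xn_{x+1}+h(n_1+n_L)\Big)+\mathcal N\cot p. \tag{4.2}
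$$

**Proposition 4.2.** *There are functions $\mu_B,e_B,b_B,v_B,K_B,\alpha_B$, analytic in a fixed neighbourhood of $a=0$ and real for real $a$, with the following properties.*

*For each partition $\varpi$, bounded $s_N$ and large $\ell$, the operator (4.2) has an $N$-particle eigenvalue, analytic in that neighbourhood, of the form*
$$
E_{N,\varpi}=\mu_BN+\ell e_B+b_B+\frac{\pi v_B}\ell\Big(\frac{(s_N-\alpha_B)^2}{2K_B}+|\varpi|-\frac1{24}\Big)+O(\ell^{-2}). \tag{4.3}
$$
*Any finite family of these eigenvalues occurs in the spectrum, counted with multiplicity. At $a=0$ they are the free levels, and $E_{N,\emptyset}$ is the energy of the Fermi sea.*

*The map $a\mapsto(v_B,K_B,\alpha_B)$ sends $0$ to $(1,1,0)$ and has invertible differential there.*

The proof is in Appendix A. We will use twice the following consequence of the density of $\ell/\pi$ modulo $1$:

(∗) If $c_1\ell+c_2N+c_3\to0$ along all pairs $(\ell,N)$ with $|s_N|\le\frac14$, then $c_1=c_2=c_3=0$.

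## 4.3 Vanishing of the beta function

Let $u_B(a)$ be the function $u(a)$ of the reference model, and let $\mathsf A=du_B(0)$.

**Theorem 4.3.** *The map $\mathsf A:\mathbb C^3\to\mathbb B^c$ is invertible, and $B\equiv0$.*

*Proof.* Suppose that $B=B_n+O(|u|^{n+1})$, with $B_n$ homogeneous of degree $n\ge2$. We show that $B_n=0$; induction on $n$ then gives $B\equiv0$.

Fix $a\in\mathbb C^3$, and put $f=B_n(\mathsf Aa)$. Consider the reference model with parameters $\epsilon a$. We write $[\,\cdot\,]_m$ for the coefficient of $\epsilon^m$.

*Step 1: a true orbit, to order $n$.* Take $\nu=\nu(\epsilon a)+\nu_n\epsilon^n$. For each fixed $j$, its $\mathcal R$-orbit has the form
$$\mathbf V_j=\tilde{\mathbf V}_j(\epsilon a)+\epsilon^nX_j+O(\epsilon^{n+1}).$$
By (4.1) and Cauchy's estimate, $[\tilde{\mathbf V}_j]_1=\mathsf Aa+O(\gamma^{-\theta j})$. Therefore
$$X_{j+1}=\mathcal L_jX_j+f+O(\gamma^{-\theta j}),\qquad X_{j_0}=\nu_n\gamma^{j_0}\mathbf n,$$
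where $\mathcal L_j=d\mathcal R(\sigma_j,0,0)=\mathcal L+O(\gamma^{-j})$.

Since $\mathcal Lf=f$, the sequence $X_j-jf$ solves the recursion with a summable source. By (3.2) we may pass to the quotient by $\mathbf n$. There $\mathcal L$ is power bounded, so this sequence is bounded modulo $\mathbf n$. Its $\mathbf n$-component obeys $y_{j+1}=\gamma y_j+O(1)$, with a source independent of $\nu_n$. One choice of $\nu_n$ makes $y_j$ bounded. With that choice,
$$X_j=jf+O(1). \tag{4.4}$$

*Step 2: comparison with the exact energy.* Let $|s_N|\le\frac14$ and $\varphi=0$, and write $s=s_N$. The ground state of $H_0$ is simple and has $N$ particles. At fixed $\ell$ it follows that
$$-\beta^{-1}\log Z\to E_{N,\emptyset}+\nu N\qquad(\beta\to\infty),$$
uniformly for complex $\epsilon$ near $0$. Choose $\beta=\beta(\ell)$ so large that the Taylor coefficients of order at most $n$ differ from their limits by $O(\ell^{-2})$.

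We take these coefficients in (3.6). More precisely, we use the true orbit up to an index $J'\ge J$ and $\tilde{\mathbf V}_j$ afterwards, extract the coefficient, and let $J'\to\infty$. The series converge by (4.4) and (3.7), and the coefficients of $\beta\ell$ and $\beta$ are independent of $\ell$.

For $u\in\mathbb B^c$, let $\mathsf F_g(u)$ be the derivative of $-\Phi/t$ at $\epsilon=0$ in the direction of the constant sequence $u$. Along $\tilde{\mathbf V}_j(\epsilon a)$, the function $\Phi/t$ is bounded on a disc independent of $\ell$. Cauchy's estimate, (3.7) and (4.4) therefore give
$$
-[\Phi]_1/t=\mathsf F_g(\mathsf Aa)+O(\ell^{-\theta}),\qquad
-[\Phi]_n/t=J\,\mathsf F_g(f)+O(1). \tag{4.5}
$$
Both quantities are $O(\log\ell)$. Comparing (3.6) with (4.3), and using (∗), we see that the terms affine in $\ell$ and $N$ cancel. Thus, for $m=1$ and $m=n$,
$$
-[\Phi]_m/t=[\mathcal C_s(\epsilon a)]_m+O(\ell^{-1}),\qquad
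\mathcal C_s=\pi v_B\Big(\frac{(s-\alpha_B)^2}{2K_B}-\frac1{24}\Big). \tag{4.6}
$$

*Step 3: conclusion.* At $a=0$,
$$d\mathcal C_s=\pi\Big[\Big(\frac{s^2}2-\frac1{24}\Big)dv_B-\frac{s^2}2\,dK_B-s\,d\alpha_B\Big].$$
By Proposition 4.2, these functionals have no common non-zero null vector as $s$ ranges over $[-\frac14,\frac14]$. Every such $s$ is a limit of values of $s_N$.

For $m=1$, equations (4.5) and (4.6) give $\mathsf F_g\circ\mathsf A=d\mathcal C_s+o(1)$. So $\mathsf A$ is injective, and hence invertible. For $m=n$ they give $\mathsf F_g(f)=O(1/J)$. Letting $\ell\to\infty$, we find $d\mathcal C_s(\mathsf A^{-1}f)=0$ for every $s$. Thus $f=0$. Since $a$ was arbitrary, $B_n=0$. ∎

# 5. Proof of the main theorem

**Universality.** Since $B=0$, the orbits of Lemma 4.1 are true orbits, for every model. Define
$$
\mathcal Z(v,K,\alpha;g)=\frac1{\eta(q)}\sum_{n\in\mathbb Z}e^{i\varphi n}q^{(n+s-\alpha)^2/2K},\qquad q=e^{-\pi vt}.
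$$

We first compute $Z_0$. The Euler–Maclaurin formula gives, with $s=s_N$,
$$
\sum_{m=1}^N\varepsilon\Big(\frac{\pi m}\ell\Big)=\frac\ell\pi\int_0^p\varepsilon-\frac{\varepsilon(0)}2+\frac\pi\ell\Big(\frac{s^2}2-\frac1{24}\Big)+O(\ell^{-2}).
$$
Factor the weight of this Fermi sea out of $Z_0$. In the remaining particle and hole factors, linearize $\varepsilon$ at $p$; this changes the logarithm by $O(t/\ell)$. The resulting product is
$$\prod_{n\ge1}(1+e^{i\varphi}q^{n-1/2+s})(1+e^{-i\varphi}q^{n-1/2-s}),\qquad q=e^{-\pi t}.$$
By Jacobi's triple product, multiplying it by $q^{s^2/2-1/24}$ gives $\mathcal Z(1,1,0;g)$.

Combine this with (3.6), (4.1) and Proposition 3.4. For every model, with $\nu=\nu(a)$, and every admissible $g$, we obtain
$$
\log Z=i\varphi N-\beta(\ell e+b)+\log\mathcal Z^*(u(a);g)+O(t\ell^{-\theta}), \tag{5.1}
$$
where
$$\mathcal Z^*(u;g)=\mathcal Z(1,1,0;g)\,e^{\Phi^*(\mathbf V^*(u);g)}.$$
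The functions $e(a)$ and $b(a)$ are analytic, and real for real $a$. The function $\mathcal Z^*$ does not depend on the model.

**Identification of the universal function.** We claim that, in the geometries (2.2),
$$\mathcal Z^*(u_B(a);g)=\mathcal Z(v_B,K_B,\alpha_B;g). \tag{5.2}$$

Work in the reference model. For $|s_N|\le\frac14$ and $\varphi=0$, divide (5.1) by $\beta$ and let $\beta\to\infty$. Vitali's theorem gives $E_{N,\emptyset}+\nu N=\ell e+b+O(1/\ell)$. By (4.3) and (∗), we have $(\nu,e,b)=(-\mu_B,e_B,b_B)$.

Fix $\ell_*>0$ and $|s|\le\frac12$. Since $1/\pi$ is irrational, we can choose integers $\ell\to\infty$, $N$ and $j$ with $\gamma^{-j}\ell\to\ell_*$ and $s_N\to s$. For real $a$, let $\mathfrak n_\ell$ be the counting measure of the eigenvalues of
$$\ell\,(H_0+U+\nu\mathcal N-\ell e-b).$$
By (5.1), and by the scale invariance and continuity of $\mathcal Z^*$, its Laplace transform converges for $c\le t\le2c$ to $\mathcal Z^*(u_B(a);g_t)$, where $g_t=(\ell_*,t\ell_*,s,0)$.

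The bound at $t=c$ gives a uniform lower bound on the eigenvalues, and controls the upper tail for every $t>c$. Any subsequential limit of $\mathfrak n_\ell$ is integer valued and contains the Bethe levels with their multiplicities. Hence, for $c<t<2c$,
$$
\mathsf D(t,a):=\mathcal Z^*(u_B(a);g_t)-\mathcal Z(v_B,K_B,\alpha_B;g_t)=\sum_ie^{-t\mathcal E_i(a)},
$$
where the $\mathcal E_i(a)$ are the other limiting levels. The left side is analytic in $a$ and vanishes at $a=0$.

Suppose that $\mathsf D$ is not identically zero along a real line $\epsilon\mapsto\epsilon a$. Then the sum is non-empty for all small $\epsilon\ne0$. For every $t$, the function $\mathsf D(t,\epsilon a)$ therefore vanishes at $\epsilon=0$ to a finite integer order $n(t)\ge1$.

For $t<t'$, monotonicity of the norms of sequence spaces gives $\mathsf D(t',\epsilon a)\le\mathsf D(t,\epsilon a)^{t'/t}$. Consequently
$$n(t')\ge\frac{t'}t\,n(t)>n(t).$$
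An integer-valued function cannot be strictly increasing on an interval. So $\mathsf D\equiv0$.

Thus the Bethe levels asymptotically exhaust every bounded energy window. Their particle numbers are known, so the traces with $e^{i\varphi(\mathcal N-N)}$ inserted converge to $\mathcal Z(v_B,K_B,\alpha_B;g)$ for all $t>c$. Comparison with (5.1) proves (5.2) for real $a$. Analyticity extends it to complex $a$.

**Proof of (a) and (b).** For the model (1.1), take $U(\lambda)=\lambda W/\sin p$, and define
$$\mu=1-\cos p-\nu\sin p,\qquad(e_\infty,e_\partial)=(e,b)\sin p,$$
$$(v/\sin p,\ K,\ \alpha)=(v_B,K_B,\alpha_B)\big(u_B^{-1}(u(\lambda))\big).$$
The local inverse exists by Theorem 4.3. For real $\lambda$, the point $u_B^{-1}(u(\lambda))$ is real, by the symmetry in Lemma 4.1. Since
$$H-\mu\mathcal N=(H_0+U+\nu\mathcal N)\sin p,$$
equations (5.1) and (5.2), at inverse temperature $\beta\sin p$, give (b).

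For $|s_N|\le\frac14$ and $\varphi=0$, they hold for arbitrarily large $t$. By Vitali's theorem, $-\beta^{-1}\log\operatorname{Tr}e^{-\beta(H-\mu\mathcal N)}$ converges to an analytic function $E(\lambda)$ on $|\lambda|<\lambda_0$. For real $\lambda$, this is the lowest eigenvalue of $H-\mu\mathcal N$.

Near $\lambda=0$, the function $E+\mu N$ is a root of the characteristic polynomial of $H$ in the $N$-particle sector. By analyticity it is a root throughout the disc. Hence it equals $E^{(0)}_{L,N}$ for real $\lambda$. As $t\to\infty$, the term $n=0$ dominates $\mathcal Z$, because $|s_N|\le\frac14$ and $\alpha$ is small. The error in (5.1), divided by $\beta$, is $O(\ell^{-1-\theta})$. This proves (a).

**Proof of (c).** It suffices to consider sequences along which $v,K,\alpha$ and $s_{N_0}$ converge, where $|s_{N_0}|\le\frac12$. Consider the counting measure of the pairs
$$(n,\mathcal E)=\big(N-N_0,\ \ell(E^{(k)}_{L,N}-\mu N-\ell e_\infty-e_\partial)\big).$$
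By (b), its transform $\sum e^{i\varphi n-t\mathcal E}$ converges to $\mathcal Z$ for $|\varphi|\le1$ and $\kappa\le t\le1/\kappa$.

For interior $t$, the measures weighted by $e^{-t\mathcal E}$ are tight. Tightness in $\mathcal E$ follows from the neighbouring values of $t$. Tightness in $n$ follows from Lévy's continuity argument at $\varphi=0$.

A characteristic function that agrees near $0$ with an entire function agrees with it everywhere. Together with uniqueness of the Laplace transform, this identifies the limit. It is the counting measure of the pairs
$$\Big(n,\ \pi v\Big(\frac{(n+s-\alpha)^2}{2K}+m_k-\frac1{24}\Big)\Big),\qquad n\in\mathbb Z,\ k\ge0.$$
Convergence of the counting measures gives convergence of their ordered atoms in each sector. This proves (c). ∎

**Proof of Corollary 1.2.** By (c), for bounded $s_N$,
$$E^{(0)}_{L,N+1}-E^{(0)}_{L,N}=\mu(p)+O(1/\ell).$$
Apply this to two nearby momenta $p,p'$, with the same $N$ and with $\ell$ of order $|p-p'|^{-1}$. We get $|\mu(p)-\mu(p')|\le C|p-p'|$. Since $\mu=1-\cos p+O(\lambda)$, the intermediate value theorem gives $p$ with $\mu=\mu_0$, provided $\kappa$ is small. The tightness just proved shows that the ground state lies in a sector with bounded $s_N$. Minimizing (c) over $N$ gives the formula. ∎

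# 6. Conclusion

**Summary.** The open chain needs no boundary counterterm. The boundary generates one marginal coupling, whose flow converges. To order $1/L$, the boundary interaction enters the spectrum only through the surface energy $e_\partial$ and the phase shift $\alpha$.

**Outlook.** We have not constructed the correlation functions, so their boundary exponents, also discussed in [A], remain open. Our radius $\lambda_0$ depends on $\theta$, and we give no rate for the remainder in (c).

# Appendix A. The Bethe ansatz

We prove Proposition 4.2. The eigenfunctions are those of [ABBBQ]. The use of the Euler–Maclaurin formula and of the dressed energy is standard; see [dVW, K]. Put $\mathsf J=(1+\delta)/\sin p$.

**Eigenfunctions.** For small $\Delta,h$, the functions
$$
\Theta(k,k')=2\arctan\frac{\Delta\sin\frac{k-k'}2}{\cos\frac{k+k'}2+\Delta\cos\frac{k-k'}2},\qquad
\vartheta(k)=2\arctan\frac{2h\sin k}{1+2h\cos k}
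$$
are analytic and small for $|k|,|k'|\le1.5<\pi/2$. Define
$$
\mathcal A(k_1,\dots,k_N)=\prod_je^{-i\vartheta(k_j)/2}\prod_{j<l}e^{\frac i2(\Theta(k_j,k_l)+\Theta(-k_j,k_l))}.
$$
Let $f(x_1,\dots,x_N)$ be the sum of $\mathcal A(k)e^{i\sum k_jx_j}$ over all signed permutations of the $k_j$, each weighted by its determinant.

The restriction of $f$ to $x_1<\dots<x_N$ satisfies the eigenvalue equation for (4.2), with eigenvalue $-\mathsf J\sum\cos k_j+N\cot p$, provided
$$f(\dots,x,x,\dots)+f(\dots,x+1,x+1,\dots)+2\Delta f(\dots,x,x+1,\dots)=0,$$
$$f(0,\dots)+2hf(1,\dots)=0,\qquad f(\dots,\ell)+2hf(\dots,\ell-1)=0.$$
These conditions replace the forbidden hops by the interaction terms. The first holds because $\mathcal A(\dots,k,k',\dots)/\mathcal A(\dots,k',k,\dots)=e^{i\Theta(k,k')}$. The second holds because $\mathcal A(k,\dots)/\mathcal A(-k,\dots)=e^{-i\vartheta(k)}$. The third follows from
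$$
2\ell k_j=2\pi I_j+2\vartheta(k_j)+\sum_{l\ne j}\big(\Theta(k_j,k_l)+\Theta(k_j,-k_l)\big),\qquad I_j\in\mathbb Z. \tag{A.1}
$$
For a partition $\varpi_1\ge\varpi_2\ge\cdots$ we choose $I_j=j+\varpi_{N+1-j}$.

**Solution of the Bethe equations.** Put $\zeta(k)=\vartheta(k)-\frac12\Theta(k,0)-\frac12\Theta(k,-k)$. Let $\mathfrak m$ be a functional of norm less than $1$ on the bounded holomorphic functions in $|y|<1.3$, which vanishes on odd functions. Let $|\tau|<1$. For small $\Delta,h$, the equation
$$\mathsf k(y)=y+\mathfrak m\big[\Theta(\mathsf k(y),\mathsf k(\cdot))\big]+\tau\zeta(\mathsf k(y)) \tag{A.2}$$
is a contraction on the set $\sup|\mathsf k(y)-y|\le0.1$. Its solution is odd and analytic in all parameters. Hence
$$\mathcal G(\mathfrak m,\tau)=-\mathsf J\,\mathfrak m[\cos\mathsf k]$$
is analytic too.

Take $\tau=1/\ell$ and $\mathfrak m=\frac1{2\ell}\sum_I\delta_{\pi I/\ell}$, where $I$ runs over $0$ and the $\pm I_j$. Then $k_j=\mathsf k(\pi I_j/\ell)$ solves (A.1), and
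$$E_{N,\varpi}=\ell\,\mathcal G(\mathfrak m,1/\ell)+\mathsf J/2+N\cot p .$$

At $a=0$, the vectors $f$ are distinct Slater determinants. Any finite family is therefore linearly independent for generic $a$. So $\prod(x-E_{N,\varpi})$ divides the characteristic polynomial for generic $a$, and by continuity for all $a$. This proves the assertion about multiplicities.

**Finite-size expansion.** For even $\phi$, put $\mathfrak m_y[\phi]=\frac1\pi\int_0^y\phi$ and $\mathfrak m'[\phi]=\phi'(p)$. The midpoint Euler–Maclaurin formula gives, in norm,
$$
\mathfrak m=\mathfrak m_{p+\pi s_N/\ell}+\frac\pi{\ell^2}\Big(|\varpi|-\frac1{24}\Big)\mathfrak m'+O(\ell^{-3}).
$$
Let $G(y,\tau)=\mathcal G(\mathfrak m_y,\tau)$. With all derivatives evaluated at $(p,0)$, define
$$
v_B=d_{\mathfrak m}\mathcal G(\mathfrak m_p,0)[\mathfrak m'],\qquad
K_B=\frac{v_B}{\pi G_{yy}},\qquad
\alpha_B=-\frac{G_{y\tau}}{\pi G_{yy}}.
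$$
Expand $\ell G(p+\pi s_N/\ell,1/\ell)$ to second order. The terms of order zero and one are affine in $\ell$ and $N$. We obtain (4.3), provided
$$G_{\tau\tau}G_{yy}=G_{y\tau}^2. \tag{A.3}$$

**Proof of (A.3).** It is enough to consider real parameters. For $\mathfrak m=\mathfrak m_y$, put $Q=\mathsf k(y)$ and $\rho=(\mathsf k^{-1})'/2\pi$. Differentiating (A.2) gives
$$(1+\mathcal K_Q)\rho=(1-\tau\zeta')/2\pi,$$
where $\mathcal K_Q$ has kernel $\partial_k\Theta(k,k')/2\pi$ on $[-Q,Q]$.

Set $\bar\mu=\pi G_y(p,0)$. Since $\int_{-Q}^Q\rho=y/\pi$,
$$G(y,\tau)-\frac{\bar\mu y}\pi=\int_{-Q}^Q(-\mathsf J\cos k-\bar\mu)\rho(k)\,dk=:\Omega(Q,\tau).$$
At fixed $Q$, this is affine in $\tau$. Differentiating the integral equation in $Q$, and using evenness, gives
$$\partial_Q\Omega=2\rho(Q)\epsilon_Q(Q),\qquad\epsilon_Q=(1+\mathcal K_Q^{\mathsf t})^{-1}(-\mathsf J\cos-\bar\mu).$$
The function $\epsilon_Q$ is independent of $\tau$.

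Let $Q_0$ correspond to $(y,\tau)=(p,0)$. Our choice of $\bar\mu$ gives $\partial_Q\Omega(Q_0,0)=0$, so $\epsilon_{Q_0}(Q_0)=0$. Hence $\partial_Q\Omega(Q_0,\tau)=0$ for every $\tau$.

Along the curve $y(\tau)$ defined by $Q=Q_0$, we therefore have $G_y=\bar\mu/\pi$, and $G-\bar\mu y/\pi$ is affine. Differentiating these two statements gives
$$G_{yy}y'+G_{y\tau}=0,\qquad G_{y\tau}y'+G_{\tau\tau}=0.$$
This proves (A.3).

**The differential at $a=0$.** To first order in $\Delta$,
$$\Theta(y,y')+\Theta(y,-y')=\frac{4\Delta\sin y\cos y'}{\cos y+\cos y'}.$$
Insert this in (A.2) and symmetrize in $y,y'$. Up to second order in $(\Delta,h)$,
$$
\mathcal G/\mathsf J=-\mathfrak m[\cos]+\Delta\big(\mathfrak m[1]^2-\mathfrak m[\cos]^2\big)+\tau\,\mathfrak m[\zeta\sin].
$$
It follows that
$$
v_B=1+\delta+\frac{2\Delta}\pi\sin p+O(|a|^2),\qquad
K_B=1-\frac{2\Delta}\pi\sin p+O(|a|^2),
$$
while $\alpha_B(0)=0$ and $\partial_h\alpha_B(0)=-\frac4\pi\sin p$. The differential is invertible. ∎
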